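\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\p}{\mathbb P}
\newcommand{\e}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\mathrm d}
\newcommand{\ee}{\mathbf e}
\newcommand{\I}{\mathbf 1}
\newcommand{\C}{\mathcal C}
\def\te#1{\mathrm e^{#1}}
\numberwithin{equation}{section}

\begin{document}
\title{An Integral Test for L\'evy Processes and Their Drawdowns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
For an arbitrary real L\'evy process $X$ and an arbitrary concave function $g$ we decide whether $X_t>g(t)$ for arbitrarily large, or for arbitrarily small, times $t$. The probability of this event is zero or one according as the integral
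\[
\int \p\big(G<t,\ H+\widetilde X_{t-G}>g(t)\big)\,\frac{\ud t}{t}
\]
converges or diverges at the relevant end. Here $G$ is the time at which $X_u-g'(t)u$ completes its future drawup over an exponential horizon of mean $t$, $H$ is the level of $X$ at that time, and $\widetilde X$ is an independent copy of $X$. This extends Kolmogorov's test for Brownian motion to all L\'evy processes, with no assumption on the L\'evy triplet. The test comes from an estimate of boundary crossing probabilities with absolute constants. It implies that, with $p(t)=\p(X_t>g(t))$, the critical integral always lies between $\int p\,\ud t/t$ and $\int p\log(\mathrm e/p)\,\ud t/t$. We deduce a test for maximal drawdowns, and we evaluate the integrand for processes without positive jumps and for subordinators.
\end{abstract}

\maketitle

\section{Introduction}
When a log-price or the net input of a queue is modelled by a L\'evy process $X=(X_t)_{t\ge0}$, risk is often measured by the drawdown $D_t=\sup_{u\le t}X_u-X_t$ and by the maximal drawdown $\overline D_t=\sup_{u\le t}D_u$. Baurdoux, Palmowski and Pistorius \cite{BPP} studied the forward-looking versions of these quantities. The \emph{future drawdown} is the largest loss still to come before a given horizon, and the \emph{future drawup} is the largest gain. They found the exact decay of the probability that a future drawdown exceeds a high constant level, for light-tailed and for convolution-equivalent jumps.

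In this paper the level moves with time, and we ask for the exact almost sure size of gains and losses. For which functions $g$ does $X_t>g(t)$, or $\overline D_t>g(t)$, occur infinitely often (i.o.) as $t\to\infty$ or as $t\downarrow0$? For Brownian motion the answer is the test of Kolmogorov, Petrowsky \cite{Petrowsky} and Erd\H os \cite{Erdos}: under monotonicity conditions on $g$, the boundary is crossed i.o.\ if and only if
\begin{equation}\label{eq:kolm}
\int \frac{g(t)}{\sqrt t}\,\te{-g(t)^2/2t}\,\frac{\ud t}{t}=\infty .
\end{equation}
Tests of the same precision are known for random walks under moment conditions \cite{Feller}, for stable processes \cite{Breiman,Kh38}, for subordinators \cite{Pruitt91} and for linear boundaries \cite{Rogozin}. For general increments there is a large literature on the value, or the finiteness, of $\limsup X_t/g(t)$; see \cite{BDM,FP,Kh39,Klass,Kuhn,Pruitt81,Savov10}, and \cite{DM07,Savov08} for reflected processes and power boundaries. Results of that kind do not separate $g$ from $(1+o(1))g$, which is what \eqref{eq:kolm} does. To our knowledge no exact test for curved boundaries has been available for a general L\'evy process.

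We give such a test for every L\'evy process and every concave boundary. It is expressed through the future drawup of $X$ relative to the tangent of $g$. Fix $t>0$, and let $G$ be the time at which $X_u-g'(t)u$ is largest before an independent exponential time of mean $t$. Follow $X$ up to $G$, where it has level $H$, and continue with an independent copy $\widetilde X$. Put
\[
Q(t)=\p\big(G<t,\ H+\widetilde X_{t-G}>g(t)\big).
\]
The law of $(G,H)$ is a Wiener--Hopf factor, so $Q$ is given in terms of the one-dimensional distributions of $X$. Our main result (Theorem~\ref{thm:test}) is that, both at infinity and at zero,
\begin{equation}\label{eq:intro}
\p\big(X_t>g(t)\text{ i.o.}\big)=0\text{ or }1\quad\text{according as}\quad
\int Q(t)\,\frac{\ud t}{t}<\infty\text{ or }=\infty .
\end{equation}
No moments, densities, symmetry or regular variation are assumed. One consequence involves only $p(t)=\p(X_t>g(t))$. The boundary is crossed i.o.\ if $\int p\,\ud t/t=\infty$, and it is not if $\int p\log(\mathrm e/p)\,\ud t/t<\infty$. The first integral is Khintchine's test for stable processes and the second is \eqref{eq:kolm}. These two classical tests are therefore the extreme cases among all L\'evy processes.

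The classical proofs rest on sharp tail estimates, which are not available in this generality. We count instead the times at which the path lies above $g$ and is maximal relative to the tangent. The mean number of such times is exactly an integral of $Q$, and the main work is to show that they do not cluster. Three ingredients come from earlier work. Replacing a boundary by its tangent goes back, for Brownian motion, to Strassen \cite{Strassen}; see also \cite{Lerche}. The Poisson description of the concave majorant is due to Groeneboom \cite{Groeneboom}, Pitman and Uribe Bravo \cite{PUB}, and Gonz\'alez C\'azares and Mijatovi\'c \cite{GM}. Distant time scales are decoupled by the maximal correlation inequality for sums, for which see Dembo, Kagan and Shepp \cite{DKS}.

{\bf Contents.} Section~\ref{sec:repr} represents the integral of $Q$ as the mean of a counting variable. Section~\ref{sec:cross} contains the estimate of crossing probabilities. In Section~\ref{sec:test} we prove the integral test and transfer it to drawdowns. Section~\ref{sec:explicit} treats jumps of one sign, and ends with the Black--Scholes and stable models.

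\section{Main representation}\label{sec:repr}
Throughout, $X$ is a real L\'evy process with c\`adl\`ag paths and $X_0=0$. Monotone and compound Poisson processes are allowed. The function $g:(0,\infty)\to\R$ is concave, and $g'$ is its right derivative. Thus $g$ is continuous, $g'$ is non-increasing, and
\begin{equation}\label{eq:tangent}
g(u)\le g(t)+g'(t)(u-t),\qquad t,u>0 .
\end{equation}
For a c\`adl\`ag path $\omega$ we write $\omega^\vee_u=\max\{\omega_u,\omega_{u-}\}$, with $\omega^\vee_0=\omega_0$. This function is upper semicontinuous. We denote by $\ee_\lambda$ an exponential time of rate $\lambda$ and by $\widetilde X$ a copy of $X$, with $X$, $\widetilde X$ and $\ee_\lambda$ independent.

\begin{defi}\label{def:Q}
Let $\lambda>0$. For $c\in\R$, let $G_c$ be the smallest maximiser of $u\mapsto X^\vee_u-cu$ on $[0,\ee_\lambda]$, and let $H_c=X^\vee_{G_c}$. Set
\[
Q_\lambda(t)=\p\big(G_c<t,\ H_c+\widetilde X_{t-G_c}>g(t)\big),\qquad\text{where }c=g'(t).
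\]
The \emph{test function} of $X$ and $g$ is $Q(t)=Q_{1/t}(t)$.
\end{defi}

In the terminology of \cite{BPP}, $H_c-cG_c$ is the future drawup of $(X_u-cu)_{u\ge0}$ at time $0$ with horizon $\ee_\lambda$.

We use the following theorem, proved in \cite{PUB} for diffuse marginals and in \cite{GM} for every L\'evy process. Let $\Xi=\{(\ell_i,x_i)\}$ be a Poisson point process on $(0,\infty)\times\R$ with intensity
\begin{equation}\label{eq:nu}
\nu_\lambda(\ud\ell,\ud x)=\te{-\lambda\ell}\,\frac{\ud\ell}{\ell}\,\p(X_\ell\in\ud x).
\end{equation}
Then the least concave majorant of $X$ on $[0,\ee_\lambda]$ has the law of the piecewise linear function obtained by arranging the segments $(\ell_i,x_i)$ in decreasing order of their slopes $x_i/\ell_i$. We call these segments \emph{faces}. After $cu$ is subtracted, $X^\vee$ and its majorant have the same maximum and the same smallest maximiser. Hence, on a suitable probability space,
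\begin{equation}\label{eq:faces}
(G_c,H_c)=\sum_i(\ell_i,x_i)\,\I_{\{x_i/\ell_i>c\}}\qquad\text{for all }c\in\R .
\end{equation}
In particular, for $\eta\ge0$ and $\theta\in\R$,
\begin{equation}\label{eq:WH}
\e\big[\te{-\eta G_c+\mathrm i\theta H_c}\big]=\exp\int_{\{x>c\ell\}}\big(\te{-\eta\ell+\mathrm i\theta x}-1\big)\,\nu_\lambda(\ud\ell,\ud x).
\end{equation}
It follows that the precise mean of the horizon does not matter.

\begin{lemma}\label{lem:rate}
If $\lambda<\lambda'$, then $\te{-(\lambda'-\lambda)t}Q_\lambda(t)\le Q_{\lambda'}(t)\le(\lambda'/\lambda)\,Q_\lambda(t)$.
\end{lemma}
\begin{proof}
Put $\eta=\lambda'-\lambda$. By \eqref{eq:WH}, the law of $(G_c,H_c)$ at rate $\lambda'$ has density $\te{-\eta G_c}/\e[\te{-\eta G_c}]$ with respect to its law at rate $\lambda$. Since $0\le G_c\le\ee_\lambda$, the denominator lies in $[\lambda/\lambda',1]$. On $\{G_c<t\}$ the numerator lies in $[\te{-\eta t},1]$.
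\end{proof}

Now take $\lambda=1$ and write $\ee=\ee_1$. For $a>0$ let $X^a_u=X_{a+u}-X_a$, and let $(G^a_c,H^a_c)$ be the pair $(G_c,H_c)$ computed from $(X^a,\ee)$. Define the random set
\begin{equation}\label{eq:Gamma}
\Gamma_a=\big\{t\ge a:\ t=a+G^a_{g'(t)}\ \text{ and }\ X_a+H^a_{g'(t)}>g(t)\big\}.
\end{equation}
So $t\in\Gamma_a$ when the future drawup seen from time $a$, measured relative to the tangent at $t$, is completed exactly at time $t$ and above the boundary. Clearly $\Gamma_a\subset[a,a+\ee]$, and $X^\vee_t>g(t)$ for every $t\in\Gamma_a$. As $\Gamma_a$ is a section of a Borel set, the sums over $\Gamma_a$ below are universally measurable, and we work with completed measures.

\begin{prop}\label{prop:repr}
{\bf (i)} If $X_r>g(r)$ for some $r\in[a,a+\ee]$, then $\Gamma_a\ne\emptyset$.

{\bf (ii)} For every Borel set $B\subset(0,\infty)$,
\begin{equation}\label{eq:mean}
\int_0^\infty\e\big[\#(\Gamma_a\cap B)\big]\,\ud a=\int_BQ_1(t)\,\ud t .
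\end{equation}
\end{prop}

\begin{proof}
{\bf (i)} Put $Z_u=X_a+(X^a)^\vee_{u-a}$, and let $t$ be the smallest maximiser of $Z-g$ on $[a,a+\ee]$. Then $Z_t>g(t)$. By \eqref{eq:tangent}, for $u\in[a,a+\ee]$,
\[
Z_u-g'(t)u\le Z_u-g(u)+g(t)-g'(t)t\le Z_t-g'(t)t ,
\]
and the second inequality is strict when $u<t$. Hence $t=a+G^a_{g'(t)}$, and $t\in\Gamma_a$.

{\bf (ii)} Write $G(t)=G_{g'(t)}$, $H(t)=H_{g'(t)}$ and $f(t)=t-G(t)$. By \eqref{eq:faces}, $G(\cdot)$ is a convergent sum of non-decreasing step functions. Its Stieltjes measure $\ud G$ is therefore purely atomic, and $f'=1$ outside a Lebesgue null set $\mathcal N$.

The set $f(\mathcal N)$ is also null. Indeed, after removing the countably many atoms of $\ud G$, we can cover $\mathcal N$ by an open set of arbitrarily small $(\ud t+\ud G)$-measure. On each component of that open set the oscillation of $f$ is at most the measure of the component. The area formula \cite[3.1.8 and 3.2.5]{Federer}, applied on the complement of $\mathcal N$, now gives
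\begin{equation}\label{eq:area}
\int_\R\ \sum_{t:\,f(t)=a}\varphi(t)\,\ud a=\int_0^\infty\varphi(t)\,\ud t\qquad\text{for all Borel }\varphi\ge0 .
\end{equation}

Let $h(a,y)=\p(X_a>y)$. The pair $(X^a,\ee)$ has the law of $(X,\ee)$ and is independent of $X_a$, so
\[
\e\big[\#(\Gamma_a\cap B)\big]=\e\sum_{t\in B:\,f(t)=a}h\big(f(t),\,g(t)-H(t)\big).
\]
Integrating over $a>0$ and using \eqref{eq:area}, we obtain
\[
\int_B\e\big[h\big(t-G(t),\,g(t)-H(t)\big);\,G(t)<t\big]\,\ud t ,
\]
which is the right-hand side of \eqref{eq:mean}.
\end{proof}

\section{Crossing probabilities --- a uniform estimate}\label{sec:cross}
For $0<r<s$ let
\[
\C[r,s]=\{X_t>g(t)\text{ for some }t\in[r,s]\}.
\]
The next result says that $Q(t)/t$ is, up to constants, the rate at which the boundary is crossed.

\begin{theorem}\label{thm:cross}
There is an absolute constant $C$ such that, for every L\'evy process $X$, every concave function $g$ and every $T>0$,
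\begin{align}
\p\big(\C[T,2T]\big)&\le C\int_{T/2}^{4T}Q(t)\,\frac{\ud t}{t},\label{eq:upper}\\
\int_T^{2T}Q(t)\,\frac{\ud t}{t}&\le C\,\p\big(\C[T/2,4T]\big).\label{eq:lower}
\end{align}
\end{theorem}

\begin{rem}
The bound \eqref{eq:upper} is a first moment estimate. For \eqref{eq:lower} we must show that $\Gamma_a$ rarely contains two close points $u<t$, however small the crossing probability is. Between such points the average slope of the path lies in $(g'(t),g'(u)]$. If short increments of $X$ seldom have such a slope, then the pair is unlikely. If they often do, we can insert such increments into the earlier part of the path, or delete them from it. By concavity both operations preserve the crossing, and the next lemma shows that at least one of them costs only a constant factor in probability. This produces many disjoint ways of crossing, so the pair accounts for only a small part of the crossing probability.
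\end{rem}

\begin{lemma}\label{lem:slide}
Let $0<\ell\le a$ and $\alpha\le\beta$, and put $\pi=\p(X_\ell/\ell\in[\alpha,\beta])$. If $d$ is a positive integer multiple of $\ell$ with $d^2\le\pi a\ell/2$, then for all $x\in\R$
\[
\p(X_a>x)\le3\,\p(X_{a+d}>x+\alpha d)+3\,\p(X_{a-d}>x-\beta d).
\]
\end{lemma}

\begin{proof}
Let $n=\lfloor a/\ell\rfloor\ge a/(2\ell)$ and $k=d/\ell$, so that $k^2\le n\pi$. In law, $X_a$, $X_{a+d}$ and $X_{a-d}$ are sums of $n$, $n+k$ and $n-k$ independent copies of $X_\ell$ and of an independent copy of $X_{a-n\ell}$. Call a copy of $X_\ell$ \emph{marked} if it lies in $[\alpha\ell,\beta\ell]$. Let $b(n,j)=\binom nj\pi^j(1-\pi)^{n-j}$. When $b(n,j)>0$, let $P_j$ be the conditional probability of $\{X_a>x\}$ given that exactly $j$ of the $n$ copies are marked.

Adding $k$ marked copies raises the sum by at least $\alpha d$. Removing $k$ marked copies lowers it by at most $\beta d$. Hence
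\begin{align*}
\p(X_{a+d}>x+\alpha d)&\ge\sum_jb(n+k,j+k)P_j,\\
\p(X_{a-d}>x-\beta d)&\ge\sum_{j\ge k}b(n-k,j-k)P_j .
\end{align*}
If $j\le n\pi$, then
\[
\frac{b(n+k,j+k)}{b(n,j)}=\prod_{i=1}^k\frac{(n+i)\pi}{j+i}\ge\prod_{i=1}^k\Big(1+\frac i{n\pi}\Big)^{-1}\ge\te{-k^2/(n\pi)}\ge\frac13 .
\]
If $j>n\pi$, then $j>k$ and
\[
\frac{b(n-k,j-k)}{b(n,j)}=\prod_{i=0}^{k-1}\frac{j-i}{(n-i)\pi}\ge\prod_{i=0}^{k-1}\Big(1-\frac i{n\pi}\Big)\ge1-\frac{k^2}{2n\pi}\ge\frac12 .
\]
Since $\p(X_a>x)=\sum_jb(n,j)P_j$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cross}]
Replacing $X_t$ and $g(t)$ by $X_{Tt}$ and $g(Tt)$ turns $Q(t)$ into $Q(Tt)$, so we may take $T=1$. By Lemma~\ref{lem:rate}, $\te{-3}Q_1\le Q\le\te{3}Q_1$ on $[1/2,4]$. It is therefore enough to prove both bounds with $Q_1(t)\,\ud t$ in place of $Q(t)\,\ud t/t$.

If $\C[1,2]$ occurs and $2\le\ee\le3$, then Proposition~\ref{prop:repr}(i) shows that $\Gamma_a\cap[1/2,4]\ne\emptyset$ for every $a\in[1/2,1]$. So \eqref{eq:mean} gives
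\[
\tfrac12\,(\te{-2}-\te{-3})\,\p(\C[1,2])\le\int_{1/2}^4Q_1(t)\,\ud t ,
\]
which proves \eqref{eq:upper}.

To prove \eqref{eq:lower}, put
\[
\C=\C[1/2,4],\qquad N_a=\#(\Gamma_a\cap[1,2]),\qquad I=\int_1^2Q_1(t)\,\ud t=\int_0^2\e[N_a]\,\ud a .
\]
Since $I\le1$, the variable $N_a$ is a.s.\ finite for almost every $a$. By continuity of $g$, the event $\C$ occurs as soon as $X^\vee_r>g(r)$ for some $r\in(1/2,4]$. In particular $\{N_a\ge1\}\subset\C$.

\medskip
\emph{Step 1: pairs of neighbouring points.} A \emph{$v$-pair} is a pair $u<t$ of consecutive points of $\Gamma_a\cap[1,2]$ with $v<t-u\le2v$. Let $N_a(v)$ be the number of $v$-pairs. Fix an absolute integer $k_0$ with
\begin{equation}\label{eq:k0}
\sum_{k>k_0}2^{-k/6}\le\frac12\qquad\text{and}\qquad2^{k_0/3}\ge119 .
\end{equation}
At most $2^{k_0}$ of the gaps between consecutive points exceed $2^{-k_0}$, so
\begin{equation}\label{eq:split}
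N_a\le(1+2^{k_0})\I_\C+\sum_{k>k_0}N_a(2^{-k}).
\end{equation}
Fix $v=2^{-k}$ with $k>k_0$, and put $\varepsilon=v^{1/6}$. Define a measure on $\R$, of total mass $2$, by
\[
\mu(B)=\frac1v\int_0^{2v}\p(X_\ell/\ell\in B)\,\ud\ell .
\]
The \emph{slope interval} of a $v$-pair is $(g'(t),g'(u)]$. Call the pair \emph{light} if its slope interval has $\mu$-measure at most $\varepsilon$, and \emph{heavy} otherwise.

\medskip
\emph{Step 2: light pairs.} Fix $a$, and represent $(G^a_c,H^a_c)_{c\in\R}$ as in \eqref{eq:faces} by a Poisson process $\Xi$ independent of $X_a$. For a $v$-pair,
\[
t-u=G^a_{g'(t)}-G^a_{g'(u)}=\sum_i\ell_i\,\I_{\{g'(t)<x_i/\ell_i\le g'(u)\}} .
\]
So the faces with slope in the slope interval have total length greater than $v$, and each of them has length at most $2v$. If the pair is light, then its slope interval is contained in
\[
B(u)=\{c\le g'(u):\ \mu([c,g'(u)])\le\varepsilon\},
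\]
and $\mu(B(u))\le\varepsilon$. The number of light pairs is therefore at most
\begin{equation}\label{eq:lightsum}
\sum_i\frac{\ell_i}v\,\I_{\{\ell_i\le2v\}}\sum_{u\in\Gamma_a\cap[1,2]}\I_{\{x_i/\ell_i\in B(u)\}} .
\end{equation}
Whether $u\in\Gamma_a$ depends only on $X_a$ and on the faces of slope greater than $g'(u)$. It is thus unaffected by adding to $\Xi$ a face with slope in $B(u)$. By the Mecke equation \cite[Theorem 4.1]{LastPenrose} and \eqref{eq:nu}, the mean of \eqref{eq:lightsum} equals
\begin{equation}\label{eq:light}
\e\sum_{u\in\Gamma_a\cap[1,2]}\frac1v\int_0^{2v}\te{-\ell}\,\p\big(X_\ell/\ell\in B(u)\big)\,\ud\ell\ \le\ \varepsilon\,\e[N_a].
\end{equation}

\medskip
\emph{Step 3: heavy pairs.} Let $F(c)=\mu((-\infty,c])$. For integers $1\le j<6/\varepsilon$ let $c_j=\min\{c:F(c)\ge j\varepsilon/3\}$. Each of the intervals $[c_j,c_{j+1}]$ has $\mu$-measure at least $\varepsilon/3$. The slope interval of a heavy pair contains one of them: take the smallest $j$ with $j\varepsilon/3>F(g'(t))$. Slope intervals of different pairs are disjoint. Hence the number of heavy pairs is at most the number of intervals $K=[c_j,c_{j+1}]$ for which the event
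\[
E_a=\big\{\text{there are }u<t\le u+2v\text{ in }\Gamma_a\cap[1,2]\text{ with }K\subset(g'(t),g'(u)]\big\}
\]
occurs. We shall show that, for each of these intervals $K=[\alpha,\beta]$,
\begin{equation}\label{eq:claim}
\int_0^2\p(E_a)\,\ud a\le\frac{12}L\,\p(\C),\qquad\text{where }L=\Big\lfloor\frac{\varepsilon}{119\sqrt v}\Big\rfloor .
\end{equation}
By \eqref{eq:k0} we have $L\ge1$, and so $L\ge\varepsilon/(238\sqrt v)$.

First let $a<1/2$. On $E_a$ we have $\ee>1/2$. The points $u,t$ remain smallest maximisers, for their respective slopes, when $[a,a+\ee]$ is shortened to $[a+1/2,a+\ee]$. By the lack of memory of $\ee$, this gives $\p(E_a)\le\p(E_{a+1/2})$. So it is enough to prove that
\begin{equation}\label{eq:claim2}
L\int_{1/2}^2\p(E_a)\,\ud a\le6\,\p(\C).
\end{equation}

\medskip
\emph{Step 4: proof of \eqref{eq:claim2}.} Let $a\in[1/2,2]$, and let $m=\sup\{r>0:g'(r)\ge\alpha\}$. On $E_a$ we have $g'(t)<\alpha\le\beta\le g'(u)$, so $u\le m\le t$. We may thus assume that $m\in[1,2]$, since otherwise $E_a$ is empty. As $G^a_c$ is non-increasing in $c$, we also have $u\le a+G^a_\alpha\le t$ on $E_a$. For a path $\omega$ put
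\[
\xi_a(\omega)=\max\Big\{\inf_{r:\,g'(r)\le\alpha}\big(g(r)-\omega^\vee_{r-a}\big),\ \inf_{r:\,g'(r)\ge\beta}\big(g(r)-\omega^\vee_{r-a}\big)\Big\},
\]
where $r$ ranges over $[\max\{a,1\},2]$ and $\inf\emptyset=\infty$. Since the path is above $g$ at both $u$ and $t$,
\begin{equation}\label{eq:Ea}
E_a\subset\big\{|a+G^a_\alpha-m|\le2v\big\}\cap\big\{X_a>\xi_a(X^a)\big\}.
\end{equation}

We have $\mu(K)\ge\varepsilon/3$, and lengths below $\varepsilon v/6$ contribute at most $\varepsilon/6$ to $\mu(K)$. So there is an $\ell\in[\varepsilon v/6,2v]$ with $\pi=\p(X_\ell/\ell\in K)\ge\varepsilon/12$. Choose a multiple $\delta$ of $\ell$ in $[5v,7v]$, and let $d\in\{\delta,2\delta,\dots,L\delta\}$. Then $d\le\varepsilon\sqrt v/17\le1/4$ and
\[
d^2\le\frac{\varepsilon^2v}{288}\le\frac{\pi a\ell}2 ,
\]
so Lemma~\ref{lem:slide} applies. For every $b>0$, the pair $(X^b,\ee)$ is independent of $X_b$, and its law does not depend on $b$. We condition on $(X^a,\ee)$ in \eqref{eq:Ea} and apply the lemma with $x=\xi_a(X^a)$. This gives
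\begin{align}
\p(E_a)\le{}&3\,\p\big(|a+G^{a+d}_\alpha-m|\le2v,\ X_{a+d}>\xi_a(X^{a+d})+\alpha d\big)\nonumber\\
&+3\,\p\big(|a+G^{a-d}_\alpha-m|\le2v,\ X_{a-d}>\xi_a(X^{a-d})-\beta d\big).\label{eq:shifted}
\end{align}

On the first event in \eqref{eq:shifted} there is an $r\in[1,2]$ with $g'(r)\le\alpha$ and
\[
X^\vee_{r+d}>g(r)+\alpha d\ge g(r+d),
\]
where we used \eqref{eq:tangent}. On the second there is an $r\in[1,2]$ with $g'(r)\ge\beta$ and
\[
X^\vee_{r-d}>g(r)-\beta d\ge g(r-d).
\]
Both events are thus contained in $\C$. With the notation
\[
A(b,z)=\C\cap\big\{|b+G^b_\alpha-m-z|\le2v\big\},
\]
we have shown that $\p(E_a)\le3\,\p(A(a+d,d))+3\,\p(A(a-d,-d))$.

Since $\delta>4v$, the events $A(b,j\delta)$, $j\in\mathbb Z$, are disjoint for each fixed $b$. We integrate over $a$, substitute $b=a\pm d$, and sum over the $L$ values of $d$. The result is
\[
L\int_{1/2}^2\p(E_a)\,\ud a\le3\int_{1/4}^{9/4}\sum_{j\in\mathbb Z}\p\big(A(b,j\delta)\big)\,\ud b\le6\,\p(\C).
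\]
This proves \eqref{eq:claim2}, and hence \eqref{eq:claim}.

\medskip
\emph{Step 5: conclusion.} There are at most $6/\varepsilon$ intervals $K$. So \eqref{eq:light} and \eqref{eq:claim} give
\[
\int_0^2\e[N_a(v)]\,\ud a\le\varepsilon I+\frac{72}{\varepsilon L}\,\p(\C)\le v^{1/6}\big(I+C_1\p(\C)\big),
\]
with $C_1=72\cdot238$. By \eqref{eq:split} and \eqref{eq:k0},
\[
I\le2(1+2^{k_0})\,\p(\C)+\tfrac12\big(I+C_1\p(\C)\big).
\]
Since $I$ is finite, \eqref{eq:lower} follows.
\end{proof}

\section{Asymptotic behaviour --- the integral test}\label{sec:test}
We now pass from one time scale to all of them. An inequality holds \emph{i.o.\ at infinity} if it holds for arbitrarily large $t$, and \emph{i.o.\ at zero} if it holds for arbitrarily small $t>0$.

\begin{theorem}\label{thm:test}
Let $X$ be any real L\'evy process, let $g:(0,\infty)\to\R$ be concave, and let $Q$ be the test function of Definition~\ref{def:Q}.

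{\bf (i)} The probability that $X_t>g(t)$ i.o.\ at infinity is $0$ if $\int_1^\infty Q(t)\,\ud t/t<\infty$, and is $1$ otherwise.

{\bf (ii)} The probability that $X_t>g(t)$ i.o.\ at zero is $0$ if $\int_0^1Q(t)\,\ud t/t<\infty$, and is $1$ otherwise.
\end{theorem}

\begin{cor}\label{cor:sandwich}
Let $p(t)=\p(X_t>g(t))$. Then
\begin{equation}\label{eq:plogp}
Q(t)\le p(t)\log\frac{\mathrm e}{p(t)},
\end{equation}
the right-hand side being $0$ when $p(t)=0$. Both at infinity and at zero,
\begin{align*}
\int p(t)\,\frac{\ud t}t=\infty\quad&\Longrightarrow\quad\p\big(X_t>g(t)\text{ i.o.}\big)=1,\\
\int p(t)\log\frac{\mathrm e}{p(t)}\,\frac{\ud t}t<\infty\quad&\Longrightarrow\quad\p\big(X_t>g(t)\text{ i.o.}\big)=0 .
\end{align*}
\end{cor}

\begin{rem}
\begin{itemize}
\item[{\bf (i)}] Concavity is needed only near the end under consideration, since $g$ can be continued along a tangent. The function $g$ need not be positive or monotone.
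\item[{\bf (ii)}] Applied to the dual process $\widehat X=-X$, the theorem decides whether $X$ falls below a convex boundary i.o. The test function is then built from future drawdowns.
\item[{\bf (iii)}] Each of the two integrals in Corollary~\ref{cor:sandwich} is the exact test for some processes; see Section~\ref{sec:BS}.
\end{itemize}
\end{rem}

The proof uses a converse to the Borel--Cantelli lemma that holds for every L\'evy process. The covariance bound in it is a case of the maximal correlation inequality \cite{DKS}; we include the short argument.

\begin{lemma}\label{lem:BC}
Let $A_k\in\sigma(X_t:2^{k-1}\le t\le2^{k+2})$, where $k$ ranges over a set of integers. If $\sum_k\p(A_k)=\infty$, then a.s.\ infinitely many of the $A_k$ occur.
\end{lemma}

\begin{proof}
Let $k\ge j+3$, and put $s=2^{j+2}$, $t=2^{k-1}$ and $n=t/s$. Write $(\mathcal F_u)$ for the filtration of $X$. By the Markov property, $\p(A_k\mid\mathcal F_t)-\p(A_k)=f(X_t)$ for some function $f$. Let
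\[
f_i=\e\big[f(X_t)\mid X_{is}-X_{(i-1)s}\big],\qquad i=1,\dots,n .
\]
These are the projections of $f(X_t)$ onto $n$ mutually orthogonal spaces of centred variables, and they have the same law. By Bessel's inequality, $n\,\e[f_1^2]\le\e[f(X_t)^2]\le\p(A_k)$. Since $A_j\in\mathcal F_s$ and $\e[f(X_t)\mid\mathcal F_s]=f_1$, we obtain
\[
|\mathrm{Cov}(\I_{A_j},\I_{A_k})|\le2^{(3-|k-j|)/2}\sqrt{\p(A_j)\p(A_k)} .
\]
For $|k-j|<3$ this bound holds by the Cauchy--Schwarz inequality. So every finite sum of distinct $\I_{A_k}$ has variance at most a constant times its mean. By Chebyshev's inequality the partial sums tend to infinity in probability. Being monotone, they do so a.s.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:test}]
Let $k$ range over the non-negative integers in case (i) and over the negative integers in case (ii). If the integral converges, then $\sum_k\p(\C[2^k,2^{k+1}])<\infty$ by \eqref{eq:upper}, and the Borel--Cantelli lemma applies. If it diverges, then $\sum_k\p(\C[2^{k-1},2^{k+2}])=\infty$ by \eqref{eq:lower}, and Lemma~\ref{lem:BC} applies.
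\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sandwich}]
Fix $t$, put $c=g'(t)$, and let $h(u,x)=\p(x+X_{t-u}>g(t))$ for $0\le u<t$. Then $Q(t)=\e[h(G_c,H_c);G_c<t]$. The function $h$ is lower semicontinuous, by the portmanteau theorem. On $\{G_c<t\}$, the point $(G_c,H_c)$ is a limit of points $(r,X_r)$ with $r\in[0,t)$ rational. So $h(G_c,H_c)\le M$, where $M$ is the supremum of $h(r,X_r)$ over such $r$.

The process $h(r,X_r)$ is a martingale with values in $[0,1]$ and mean $p(t)$. By Doob's inequality,
\[
Q(t)\le\e[M]\le\int_0^1\min\{1,p(t)/y\}\,\ud y=p(t)\log\frac{\mathrm e}{p(t)} .
\]
This is \eqref{eq:plogp}, and the second implication follows from Theorem~\ref{thm:test}. The first follows from Lemma~\ref{lem:BC}, because $p(t)\le\p(\C[2^k,2^{k+1}])$ for $t\in[2^k,2^{k+1}]$.
\end{proof}

\subsection{Drawdowns}
The drawdown always dominates the loss $\widehat X_t=-X_t$. Under a weak balance condition the two have exactly the same upper functions.

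\begin{cor}\label{cor:drawdown}
Let $g$ be positive, non-decreasing and concave, and let $\widehat Q$ be the test function of $\widehat X$ and $g$.

{\bf (i)} Suppose that $\liminf_{t\to\infty}\p(X_t\le0)>0$ and that $g$ is unbounded. Then the probability that $\overline D_t>g(t)$ i.o.\ at infinity is $0$ if $\int_1^\infty\widehat Q(t)\,\ud t/t<\infty$, and is $1$ otherwise.

{\bf (ii)} Suppose that $\liminf_{t\downarrow0}\p(X_t\le0)>0$. Then the probability that $\overline D_t>g(t)$ i.o.\ at zero is $0$ if $\int_0^1\widehat Q(t)\,\ud t/t<\infty$, and is $1$ otherwise.

Both statements also hold with $D_t$ in place of $\overline D_t$.
\end{cor}

\begin{rem}
The hypotheses on $X$ hold for all symmetric processes. The hypothesis in (i) cannot be dropped. If $X$ drifts to $+\infty$, then $\widehat X$ is eventually negative, while $\overline D$ may be unbounded. The growth of $\overline D$ is then a question about maxima of independent excursion heights; see \cite{BPP,DM05} for the relevant tails. The corollary does not cover oscillating processes with $\liminf\p(X_t\le0)=0$.
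\end{rem}

\begin{proof}[Proof of Corollary \ref{cor:drawdown}]
Since $\overline D_t\ge D_t\ge\widehat X_t$, the divergent cases follow from Theorem~\ref{thm:test}. Suppose that the integral converges. By the assumptions on $g$, it is enough to show that a.s.\ $D_t\le g(t)$ near the relevant end.

We claim that if $\p(\widehat X_u\ge-y)\ge\rho$ for all $u\le2T$, then
\begin{multline}\label{eq:ott}
\rho\,\p\big(D_t>g(t)\text{ for some }t\in[T,2T]\big)\\
\le\p\big(\widehat X_t>g(t)-y\text{ for some }t\in[T,2T]\big).
\end{multline}
This is Ottaviani's argument, run backwards in time. Take a finite subset of $[0,2T]$. Let $u^*$ be its largest element $u$, if there is one, such that $\widehat X_t-\widehat X_u>g(t)$ for some $t\in[\max\{T,u\},2T]$. The event $\{u^*=u\}$ depends only on the increments after time $u$, so it is independent of $\widehat X_u$. On $\{u^*=u,\ \widehat X_u\ge-y\}$ the event on the right of \eqref{eq:ott} occurs. Summing over $u$, and letting the finite set increase to a dense one, we obtain \eqref{eq:ott}.

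In case (ii) we may take $y=0$ and a fixed $\rho>0$ for all small $T$. Then \eqref{eq:ott}, \eqref{eq:upper} and the Borel--Cantelli lemma complete the proof.

In case (i) there are $y\ge0$ and $\rho>0$ that work for all $T$. By Theorem~\ref{thm:test}, applied to all the functions $g+\mathrm{const}$, the variable $Z=\limsup_{t\to\infty}(\widehat X_t-g(t))$ is a.s.\ equal to a constant in $[-\infty,0]$. Now $Z$ is the sum of $\widehat X_1$ and an independent variable. So if $Z$ is finite, then $X_1$ is degenerate and $X_t=\gamma t$ with $\gamma\le0$. In that case $D=\widehat X$, and we are done. If $Z=-\infty$, then Lemma~\ref{lem:BC} shows that the right-hand side of \eqref{eq:ott} is summable over $T=2^k$, $k\ge0$. The Borel--Cantelli lemma again completes the proof.
\end{proof}

\section{Explicit tests}\label{sec:explicit}
When the jumps have one sign, the Wiener--Hopf factor in Definition~\ref{def:Q} is known and the test function can be evaluated. We write $f_1\asymp f_2$ if each function is at most a constant multiple of the other.

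\begin{prop}\label{prop:sn}
Suppose that $X$ has no positive jumps, and let $\psi(\theta)=\log\e[\te{\theta X_1}]$ for $\theta\ge0$. Fix $t>0$, and suppose that $Y_u=X_u-g'(t)u$ does not have non-increasing paths. Let $\Phi_t$ be the positive root of $\psi(\theta)-g'(t)\theta=1/t$, and let $\overline Y_t=\sup_{u\le t}Y_u$. Then
\[
\te{-1}\,\Phi_t\,\e\big[\overline Y_t;\,X_t>g(t)\big]\le Q(t)\le\Phi_t\,\e\big[\overline Y_t;\,X_t>g(t)\big].
\]
\end{prop}

If $Y$ has non-increasing paths, then $G_{g'(t)}=0$ and $Q(t)=p(t)$.

\begin{proof}
Put $c=g'(t)$ and $\lambda=1/t$. Let $\tau_y=\inf\{u:Y_u>y\}$, and let $\Phi$ be the right inverse of the Laplace exponent of $Y$, so that $\Phi_t=\Phi(\lambda)$. By \cite[Section VII.1]{Bertoin}, we have $Y_{\tau_y}=y$ on $\{\tau_y<\infty\}$, and for $\eta,\theta>0$
\[
\e[\te{-\eta\tau_y}]=\te{-y\Phi(\eta)},\qquad
\e\big[\te{-\eta G_c-\theta(H_c-cG_c)}\big]=\frac{\Phi(\lambda)}{\Phi(\lambda+\eta)+\theta}.
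\]
Hence $\p(G_c\in\ud u,\ H_c-cG_c\in\ud y)=\Phi_t\,\te{-u/t}\,\p(\tau_y\in\ud u)\,\ud y$. By the strong Markov property at $\tau_y$,
\[
Q(t)=\Phi_t\int_0^\infty\e\big[\te{-\tau_y/t};\ \tau_y<t,\ X_t>g(t)\big]\,\ud y .
\]
It remains to note that $\int_0^\infty\I_{\{\tau_y<t\}}\,\ud y=\overline Y_t$.
\end{proof}

For the lower envelope of a subordinator only the one-dimensional distributions remain. The following test places no condition on the L\'evy measure; compare \cite{Breiman,FP,Pruitt91}.

\begin{cor}\label{cor:sub}
Let $S$ be a subordinator without drift, with $\e[\te{-\theta S_1}]=\te{-\phi(\theta)}$. Let $f$ be positive and convex, with $tf'(t)\ge(1+\delta)f(t)$ for some $\delta>0$ and all $t>0$. Let $\Phi_t$ be the positive root of $f'(t)\theta-\phi(\theta)=1/t$. Then, both at zero and at infinity, the probability that $S_t<f(t)$ i.o.\ is $0$ or $1$ according as
\[
\int\Phi_t\,\p\big(S_t<f(t)\big)\,f'(t)\,\ud t
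\]
converges or diverges at that end.
\end{cor}

\begin{proof}
Take $X=-S$ and $g=-f$, so that $Y_u=f'(t)u-S_u$. On $\{S_t<f(t)\}$,
\[
\frac\delta{1+\delta}\,tf'(t)\le tf'(t)-f(t)\le Y_t\le\overline Y_t\le tf'(t).
\]
By Proposition~\ref{prop:sn}, $Q(t)\asymp tf'(t)\,\Phi_t\,\p(S_t<f(t))$. Now apply Theorem~\ref{thm:test}.
\end{proof}

\subsection{The Black--Scholes and stable models}\label{sec:BS}
In the Black--Scholes model the log-price is a Brownian motion with drift. The test function is unchanged if the same linear function is subtracted from $X$ and $g$, or if both are multiplied by a positive constant. So let $X$ be a standard Brownian motion. Suppose that, near the end considered, $g(t)\ge\sqrt t$ and $\delta\le tg'(t)/g(t)\le1-\delta$ for some $\delta>0$. Then
\[
\Phi_t=g'(t)+\sqrt{g'(t)^2+2/t}\asymp g(t)/t .
\]
Given $X_t=y>g(t)$, the variable $\overline Y_t$ is at least $y-tg'(t)\ge\delta g(t)$. It is at most $y$ plus the maximum of a Brownian bridge of length $t$, whose mean is less than $\sqrt t$. Also $\e[X_t\mid X_t>g(t)]\le2g(t)$. Proposition~\ref{prop:sn} therefore gives
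\[
Q(t)\asymp\frac{g(t)^2}t\,p(t)\asymp p(t)\log\frac{\mathrm e}{p(t)}\asymp\frac{g(t)}{\sqrt t}\,\te{-g(t)^2/2t}.
\]
So Theorem~\ref{thm:test} reduces to \eqref{eq:kolm}, and the bound \eqref{eq:plogp} is attained up to a constant.

Now let $X$ be strictly stable with index $\alpha\in(1,2)$, with some positive jumps, and let $g(t)\ge t^{1/\alpha}$. By scaling and the tail estimates in \cite[Chapter VIII]{Bertoin}, both $p(t)$ and $\p(\sup_{u\le t}X_u>g(t)/2)$ are of order $t\,g(t)^{-\alpha}$. On $\{G_c<t\}$ we have $H_c\le\sup_{u\le t}X_u$, and hence
\[
Q(t)\le2\,\p\Big(\sup_{u\le t}X_u>g(t)/2\Big)\asymp p(t).
\]
By Theorem~\ref{thm:test} and Corollary~\ref{cor:sandwich}, the test is therefore the convergence of $\int p(t)\,\ud t/t$, that is, of $\int g(t)^{-\alpha}\,\ud t$. This is Khintchine's criterion \cite{Kh38}.

\end{document}
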